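# A proof of the Bollobás–Scott conjecture on judicious partitions of uniform hypergraphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bollobás and Scott conjectured in 1997 that every $r$-uniform hypergraph with $m$ edges has a partition into $k$ classes, each containing at most $m/k^r+o(m)$ edges. They proved the case $r=3$. We prove the conjecture for all $r\ge4$ and all $k$. For $r\ge16$ no error term is needed, even for weighted hypergraphs.

## 1. Introduction

In a random $k$-colouring of an $r$-uniform hypergraph with $m$ edges, each class contains $m/k^r$ edges in expectation. Vertices of high degree can prevent the classes from being close to this value simultaneously. Bollobás and Scott [1] conjectured that, for fixed $r$ and $k$, some partition nevertheless has at most $m/k^r+o(m)$ edges in every class. Complete hypergraphs show that the constant $k^{-r}$ cannot be improved.

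**Previous results.**

- For $r=3$, Bollobás and Scott [1] proved the conjecture with error $O(m^{6/7})$. Lin and Zeng [7] recently improved the error to $O(m^{2/3})$.
- A proof for $r=4$ was published in [4], but Spink and Tiba [11] report that its key lemma is incorrect.
- For general $r$, only weaker bounds were known, such as $m/(k-1)^r+o(m)$, due to Hou, Wu and Yan [3]. The conjecture is listed as open, even for $k=2$, in [9] (November 2026).

**New results.**

**Theorem 1.** Let $r\ge4$ and $k\ge2$. Every $r$-uniform hypergraph with $m$ edges has a partition into $k$ classes, each containing at most $m/k^r+O_{r,k}(m^{2r/(2r+1)})$ edges.

**Theorem 2.** Let $r\ge16$ and $k\ge2$. Every $r$-uniform hypergraph with nonnegative edge weights of total $m$ has a partition into $k$ classes, each containing weight at most $m/k^r$.

Theorem 2 fails for $r=3$, since the Fano plane has $7<2^3$ edges and is not 2-colourable. In Section 7 we also disprove the conjectured extension of Theorem 1 to non-uniform hypergraphs.

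**Method.** Our use of restricted randomisation draws in part on an idea of Jagadeesan, Pillai and Volfovsky [5] from the design of network experiments. They view an assignment as a colouring and restrict its randomisation so that balance is built in. They then bound the bias by exchanging two matched vertices, so that only adjacent pairs contribute.

We restrict the randomisation so that the first class meets its bound in every outcome. It then suffices to control the second class in expectation. A pair of vertices is chosen during the process. The two roles a vertex can play in this pair are estimated together, in (7), which resembles the exchange in [5]. The remaining bias comes only from intersecting edges, which also supply a gain that pays for it. No theorem of [5] is used.

Random arrival times are borrowed from the greedy colourings of Pluhár [10] and Cherkashin and Kozik [2]. Our correction for overshooting is analogous to Lorden's inequality [6]. The separation of high and low degrees comes from [1], and Lemma 5 replaces the convexity used for $r=3$ in [7, 8].

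## 2. Bipartitions with one shared vertex

Let $V$ be a finite set whose $r$-subsets $e$ have weights $w_e\ge0$ summing to $1$. Write $X(S)=\sum_{e\subseteq S}w_e$. Fix $0<p\le1/2$ and put
$$q=1-p,\qquad \rho=p/q,\qquad \tau=p^r,\qquad \kappa=pq^{r-1},\qquad c_0=q^r-\kappa\ge0 .$$

For $v\notin S$, let $\alpha_v(S)=X(S+v)-X(S)$. Let $y_v(S)$ be the least $y\in[0,1]$ with $X(S)+(1-y)\alpha_v(S)\le\tau$, and set $y_v(S)=1$ if $X(S)>\tau$. Thus $y_v(S)$ is the fraction of $v$ that does not fit alongside $S$. Both $\alpha_v$ and $y_v$ are nondecreasing in $S$, and $y_v(S)>0$ exactly when $X(S+v)>\tau$.

For a parameter $a\ge1$, define on $[0,1]$
$$\Pi(y)=\frac{a^2y}{1-y+a^2y},\qquad \Xi(y)=\int_0^y\Pi,\qquad b(y)=(1-y)\Pi(y).$$
The function $\Pi$ is increasing and concave. Put $\mu=\Xi(1)\le1$ and $\beta=\max b=a^2/(1+a)^2$. Finally, let $\Lambda=\Lambda_0+\Lambda_1$, where
$$\Lambda_0=\frac{r-1}{\kappa p^{r-1}}\int_0^p t^r(1-t)^{r-2}\,dt,\qquad \Lambda_1=\frac{r-1}{\kappa p^{r-1}}\int_p^1t^{r-2}\big((1-t)^r-c_0\big)_+\,dt .$$

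**Proposition 3.** Suppose that
$$2\mu+\beta\Lambda\le pr. \tag{1}$$
Then there is a partition $V=A\cup\{w\}\cup A'$ such that, with $y=y_w(A)$,
$$X(A)+(1-y)\alpha_w(A)\le p^r,\qquad X(A')+\Pi(y)\alpha_w(A')\le q^r .$$

The vertex $w$ is shared between the classes. The second class is charged $\Pi(y)\ge y$ for its share, and this surcharge will later pay for rounding $w$.

## 3. Proof of Proposition 3

### 3.1. Identities

Let $\mathbb E_t$ denote expectation over a random set $S$ containing each available vertex independently with probability $t$. We use Russo's formula
$$t\,\frac{d}{dt}\mathbb E_t\phi(S)=\mathbb E_t\sum_{u\in S}\big(\phi(S)-\phi(S-u)\big). \tag{2}$$
Uniformity gives
$$\sum_{u\in S}\big(X(S)-X(S-u)\big)=rX(S),\qquad \sum_{u\in S}\big(\alpha_v(S)-\alpha_v(S-u)\big)=(r-1)\alpha_v(S).$$
The slack $s(S)=(\tau-X(S))_+$ satisfies
$$s(S)-s(S+v)=\alpha_v(S)\big(1-y_v(S)\big). \tag{3}$$

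Define $h(S)=1$ if $X(S)\le\tau$, and $h(S)=\frac1{r\tau}\sum_{u\in S}s(S-u)$ otherwise. In both cases,
$$r\tau h(S)=r\,s(S)+\sum_{u\in S}\big(s(S-u)-s(S)\big). \tag{4}$$
Subtract (4) for $S+v$ from (4) for $S$, and use (3) and the second uniformity identity. This gives
$$r\tau\big(h(S)-h(S+v)\big)=\sum_{u\in S}\alpha_v(S-u)\big(y_v(S)-y_v(S-u)\big)\ge0. \tag{5}$$
Hence $h$ is nonincreasing and takes values in $[0,1]$.

### 3.2. The random partition

Put
$$R(t)=\begin{cases}(1-t)^{r-1},&t\le p,\\ \big((1-t)^r-c_0\big)_+/t,&t\ge p,\end{cases}\qquad \eta(t)=\frac{R(t)}{(1-t)^{r-1}} .$$
The function $\eta$ is continuous and nonincreasing, equals $1$ on $[0,p]$, and tends to $0$ at $1$.

With $\theta=t/p$ we have $(1-t)/q=1+\rho-\rho\theta\le\theta^{-\rho}$. Also $\theta^{-r\rho}\le1-\rho+\rho\theta^{-r}$. Therefore $(1-t)^r\le c_0+\kappa\theta^{-r}$, and so
$$t^{r+1}R(t)\le\kappa p^r \tag{6}$$
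for $t\ge p$. The same bound holds for $t\le p$, because $t^{r+1}(1-t)^{r-1}$ increases on $[0,1/2]$.

Give the vertices independent uniform arrival times in $[0,1]$, and let $S_t$ be the set that has arrived by time $t$. Choose an independent *deadline* $C$ with $\mathbb P(C>t)=\eta(t)$. Let $T$ be the first time at which $X(S_T)>\tau$, and let $v_0$ be the vertex arriving then.

1. Admit every vertex arriving before $T$.
2. At time $T$, draw a pair $(u,d)$, where $u\in S_T$ and $0<d<s(S_T-u)$, with density $1/(r\tau)$. The total probability is $h(S_T)$. With the remaining probability, draw nothing.
3. If nothing is drawn, or if $C<T$, output $(A,w)=(S_T-v_0,\,v_0)$.
4. Otherwise call $u$ the *reserve* and admit $v_0$. Continue admitting arrivals as long as their times $t$ satisfy $t<C$ and $s(S_t-u)>d$. If $S$ is the final admitted set, output $(A,w)=(S-u,\,u)$.

In every outcome $X(A)\le\tau$, so the first inequality of Proposition 3 holds. The process also has the following property.

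> $(*)$ Condition on the arrival times and on $C$, and let $T\le t<C$ and $u\in S_t$. The probability that $u$ is the reserve and all of $S_t$ is admitted is $s(S_t-u)/(r\tau)$.

For $u\notin S_T$, both quantities are zero.

Let $A'=V\setminus(A+w)$. Assign the value $0$ to vertices of $A$, the value $\Pi(y_w(A))$ to $w$, and the value $1$ to vertices of $A'$. Let $Z_f$ be the product of these values over an $r$-set $f$. The left side of the second inequality in Proposition 3 is $\sum_fw_fZ_f$. It therefore suffices to prove
$$\mathbb E Z_f\le q^r\qquad\text{for every } f.$$

### 3.3. The first vertex of an edge

Fix $f$ and $v\in f$, and let $I_v=\mathbb E[Z_f\mathbf 1\{v\text{ arrives first in }f\}]$. From now on, $S$ ranges over subsets of $U=V\setminus f$, also under $\mathbb E_t$. Abbreviate
$$\alpha=\alpha_v(S),\qquad y=y_v(S),\qquad \alpha^u=\alpha_v(S-u),\qquad y^u=y_v(S-u).$$
Define
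$$K=\frac1{r\tau}\sum_{u\in S}\alpha^u(y-y^u)\Pi(y^u),\qquad K'=\frac1{r\tau}\sum_{u\in S}\alpha^u(y-y^u)\Pi(y),$$
$$D=\frac1{r\tau}\sum_{u\in S}\alpha^u\big(\Xi(y)-\Xi(y^u)\big),\qquad G=\frac{\alpha\,b(y)}{r\tau}=\frac{s(S)\Pi(y)}{r\tau}.$$
The last equality follows from (3). Since $\Pi$ is concave, the trapezoid rule gives
$$K+K'\le2D. \tag{7}$$

Suppose $v$ arrives first in $f$ and $Z_f>0$. If $v$ is admitted, it must be the reserve, and no other vertex of $f$ is admitted. This leaves three cases.

**(a) The vertex $v$ is not admitted.** Suppose it arrives at time $t$, after the set $S$. Its value is $\Pi(y)$, and the rest of $f$ arrives later with probability $(1-t)^{r-1}$. By $(*)$, this case contributes at most $\int_0^1(1-t)^{r-1}\mathbb E_tN\,dt$, where
$$N=\Pi(y)\big(1-\eta(t)h(S+v)\big).$$

**(b) The vertex $v$ is the reserve, and an arrival $u\in U$ ends the process before the deadline and before any other vertex of $f$ arrives.** Suppose $u$ arrives at time $t$, and write $S=S_t-v$. The conditions on the times of $f$ and on $C$ have probability $tR(t)$. The value of $v$ is $\Pi(y^u)$.

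If $y^u>0$, then by $(*)$ the process ends in this way with conditional probability $(s(S-u)-s(S))/(r\tau)$. By (3),
$$s(S-u)-s(S)=\alpha^u(1-y^u)-\alpha(1-y)\le\alpha^u(y-y^u).$$
Writing the sum over $u$ as $\mathbb E_t\sum_{u\in S}$ absorbs the factor $t$. So this case contributes at most $\int_0^1R\,\mathbb E_tK\,dt$.

**(c) The vertex $v$ is the reserve, and the process lasts until the earlier of the deadline and the second arrival in $f$.** The minimum of $C$ and the times of $f-v$ has density $-R'(t)$, and $v$ precedes it with probability $t$. By $(*)$, this case contributes at most $\int_0^1(-tR')\,\mathbb E_tG\,dt$.

Altogether,
$$I_v\le\int_0^1\mathbb E_t\big[(1-t)^{r-1}N+RK-tR'G\big]\,dt. \tag{8}$$

### 3.4. Times before $p$

Here $\eta=1$. Either $h(S)=1$ or $\Pi(y)=1$, so (5) gives $N=1-h(S)+K'$. By (7),
$$N+K\le1-h(S)+2D.$$
Let $\Psi(t)=\mathbb E_t(X-\tau)_+$. Since $(X-\tau)_+=X-\tau+s$, equations (2) and (4) give
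$$r\tau\,\mathbb E_t(1-h)=t\Psi'-r\Psi=t^{r+1}(\Psi/t^r)'.$$
This quantity is nonnegative, so (6) yields
$$r\int_0^p\mathbb E_t\big[(1-t)^{r-1}N+RK\big]dt\le\frac\kappa\tau\Psi(p)+2r\int_0^pR\,\mathbb E_tD\,dt. \tag{9}$$

### 3.5. Times after $p$

Let $\zeta\in(0,1)$ be an independent random variable with distribution function $\Pi$. Set
$$F(S)=X(S)+(1-\zeta)\alpha_v(S),\qquad M(S)=\frac{\mathbf 1\{F(S)>\tau\}}{r\tau}\sum_{u\in S}\big(\tau-F(S-u)\big)_+ .$$
Then $F(S)>\tau$ exactly when $\zeta<y$. Moreover,
$$\big(\tau-F(S-u)\big)_+=s(S-u+v)+\alpha^u(\zeta-y^u)_+ .$$
Integration by parts in $\zeta$ gives
$$\mathbb E_\zeta M=\frac{\Pi(y)}{r\tau}\sum_{u\in S}s(S-u+v)+K'-D=\Pi(y)h(S+v)-G+K'-D.$$
Together with (7), this implies
$$(1-t)^{r-1}N+RK\le\mathbb E_\zeta\big[(1-t)^{r-1}\mathbf 1\{F>\tau\}-RM\big]+R(D-G). \tag{10}$$

We claim that, for each fixed $\zeta$,
$$r\int_p^1\mathbb E_t\big[(1-t)^{r-1}\mathbf 1\{F>\tau\}-RM\big]dt\le c_0+\frac\kappa\tau\mathbb E_p\min(F,\tau). \tag{11}$$

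Write $F(S)=\sum_{g\subseteq S}\omega_g$, where $\omega_g\ge0$ and $|g|\in\{r-1,r\}$. Let $H(t)=\mathbb P_t(F(S)>\tau)$ and $H_g(t)=\mathbb P_t(F(S\cup g)>\tau)$. These functions are nondecreasing.

Call $u\in S$ *pivotal* if $F(S-u)\le\tau<F(S)$. By (2), the expected number of pivotal vertices is $tH'$. Similarly, the expected sum of $F(S-u)$ over pivotal $u$ is $\sum_g\omega_gt^{|g|+1}H_g'$. Hence
$$r\,\mathbb E_tM=tH'-\frac1\tau\sum_g\omega_gt^{|g|+1}H_g' .$$
After integration by parts, the left side of (11) equals
$$q^rH(p)+\int_p^1\big((1-t)^r-tR\big)H'\,dt+\frac1\tau\sum_g\omega_g\int_p^1t^{|g|+1}R\,H_g'\,dt.$$
For $t\ge p$ we have $(1-t)^r-tR\le c_0$, and (6) gives $t^{|g|+1}R\le\kappa p^{|g|}$. The expression is therefore at most
$$c_0+\kappa H(p)+\frac\kappa\tau\sum_g\omega_gp^{|g|}\big(1-H_g(p)\big).$$
The last sum is $\mathbb E_p[F\mathbf 1\{F\le\tau\}]$, which proves (11).

We also record that
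$$\mathbb E_\zeta\min(F,\tau)-\min(X,\tau)=\alpha\,\mathbb E_\zeta\min(1-\zeta,1-y)=\alpha\big(\mu-\Xi(y)\big). \tag{12}$$

### 3.6. Charging the error to intersecting edges

Note that $\Psi(p)+\mathbb E_p\min(X,\tau)=\mathbb E_pX=\tau X(U)$. Combining (8)–(12) gives
$$\begin{aligned}rI_v\le{}&c_0+\kappa X(U)+\frac\kappa\tau\mathbb E_p\big[\alpha(\mu-\Xi(y))\big]\\&+r\int_0^1(1+\mathbf 1_{t<p})R\,\mathbb E_tD\,dt+r\int_0^1(-tR'-\mathbf 1_{t>p}R)\,\mathbb E_tG\,dt.\end{aligned} \tag{13}$$

Define
$$c(t)=\frac{t^rR}{\kappa p^{r-1}},\qquad \ell(t)=\frac{t^{r-1}(-tR'-\mathbf 1_{t>p}R)}{\kappa p^{r-1}} .$$
We have $c(0)=c(1)=0$. Also $0\le c\le1$, by monotonicity on $[0,p]$ and by (6) on $[p,1]$. Since $tR$ is nonincreasing on $[p,1]$, we have $\ell\ge0$. Finally,
$$c'+\ell=\frac{(r-\mathbf 1_{t>p})\,t^{r-1}R}{\kappa p^{r-1}}\ge0,\qquad \int_0^1(c'+\ell)=1+\Lambda .$$

Let $\bar b(y)=\max_{[y,1]}b$. The function $\Xi+b$ has derivative $(1-y)\Pi'\ge0$. It follows that $\Xi+\bar b$ is also nondecreasing, running from $\beta$ to $\mu$.

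For an edge $e$ with $e\cap f=\{v\}$, put
$$\xi_e(t)=\mathbb E_t\,\Xi\big(y_v(S\cup(e-v))\big),\qquad \gamma_e(t)=\mathbb E_t\,\bar b\big(y_v(S\cup(e-v))\big).$$
Then $\xi_e$ and $\xi_e+\gamma_e$ are nondecreasing, $\beta\le\xi_e+\gamma_e\le\mu$, and $0\le\gamma_e\le\beta$.

We have $\alpha_v(S)=\sum_ew_e\mathbf 1\{e-v\subseteq S\}$, with the sum over these edges. Expanding $\alpha$ and $\alpha^u$ in this way and applying (2),
$$r\tau\,\mathbb E_tD=\sum_ew_et^r\xi_e',\qquad r\tau\,\mathbb E_tG\le\sum_ew_et^{r-1}\gamma_e .$$
So (13) becomes $rI_v\le c_0+\kappa X(U)+(\kappa/p)\sum_ew_eJ_e$, where
$$J_e=\Big(\mu-\xi_e(p)+\int_0^pc\,\xi_e'\Big)+\int_0^1c\,\xi_e'+\int_0^1\gamma_e\ell .$$
The bracket is at most $\mu$. Since $c\gamma_e$ vanishes at $0$ and $1$, the remaining terms equal
$$\int_0^1c\,(\xi_e+\gamma_e)'+\int_0^1\gamma_e(c'+\ell)\le(\mu-\beta)+\beta(1+\Lambda).$$
Thus $J_e\le2\mu+\beta\Lambda\le pr$. Summing over the $r$ vertices of $f$,
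$$\mathbb EZ_f\le c_0+\kappa\Big(\sum_{e\cap f=\emptyset}w_e+\sum_{|e\cap f|=1}w_e\Big)\le c_0+\kappa=q^r .$$
This proves Proposition 3. ∎

## 4. Verifying condition (1)

We only need $p\in\mathcal P=\{1/3\}\cup[2/5,1/2]$, since this set contains $\lfloor k/2\rfloor/k$ for every $k\ge2$. Put
$$a_4=10/9,\qquad a_r=(8r-11)/20\quad(r\ge5).$$

**Lemma 4.** Let $p\in\mathcal P$. Condition (1) holds for $a=a_r$ when $4\le r\le15$, and for every $a\ge1$ when $r\ge16$.

*Proof.* Substituting $t=p\theta$ gives
$$\Lambda_0=\rho(r-1)\int_0^1\theta^r(1+\rho-\rho\theta)^{r-2}d\theta,$$
$$\Lambda_1=\frac{r-1}\rho\int_1^{1/p}\theta^{r-2}\big((1+\rho-\rho\theta)^r-1+\rho\big)_+d\theta .$$

*The range $2/5\le p\le1/2$.* Let
$$\lambda_r=(r-1)\int_0^1\theta^r(2-\theta)^{r-2}d\theta=\frac{4^r}{2\binom{2r}r}-1 .$$
Clearly $\Lambda_0\le\rho\lambda_r$. Convexity gives $(1+\rho-\rho\theta)^r\le1-\rho+\rho(2-\theta)_+^r$, so $\Lambda_1\le\lambda_r$. Thus $\Lambda\le\lambda_r/q$, and it suffices to show
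$$5\mu+\tfrac{25}6\beta\lambda_r\le r. \tag{14}$$

*The value $p=1/3$.* Here (1) reads
$$6\mu+3\beta\Lambda\le r. \tag{15}$$
Using $1+\rho-\rho\theta\le\theta^{-\rho}$ with $\rho=1/2$, we get
$$\Lambda_0\le\frac{r-1}{r+4},\qquad \Lambda_1\le\frac{r-1}r\int_1^4x^{-1/r}(2x^{-1/2}-1)\,dx\le\frac{r-1}r .$$
In particular $\Lambda<2$. For $r=5$ the integral is $\frac{20}3(4^{0.3}-1)-\frac54(4^{0.8}-1)<0.9$, so $\Lambda_1<0.72$. For $r=4$ we use the exact expression:
$$\Lambda_1=3\int_0^{1/3}\Big(1-2x-4x^2+x^3+\tfrac98x^4-\tfrac34x^5+\tfrac18x^6\Big)_+dx\le3\int_0^{1/3}(1-2x-3x^2)\,dx=\frac59 .$$

*Conclusion.* For $a>1$,
$$\mu=\frac{a^2}{a^2-1}-\frac{2a^2\ln a}{(a^2-1)^2}.$$
With $a=a_r$, these formulas give the following upper bounds, which prove (14) and (15) for $r\le10$.

| $r$ | 4 | 5 | 6 | 7 | 8 | 9 | 10 |
|---|---|---|---|---|---|---|---|
| $\mu$ | .5351 | .6217 | .6953 | .7487 | .7887 | .8195 | .8438 |
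| $\beta$ | .2771 | .3503 | .4214 | .4793 | .5272 | .5672 | .6011 |
| $\lambda_r$ | .829 | 1.032 | 1.217 | 1.387 | 1.547 | 1.696 | 1.838 |
| $\Lambda$ at $p=1/3$ | .931 | 1.165 | 1.334 | 1.403 | 1.459 | 1.505 | 1.543 |
| left side of (14) | 3.64 | 4.62 | 5.62 | 6.52 | 7.35 | 8.11 | 8.83 |
| left side of (15) | 3.99 | 4.96 | 5.86 | 6.51 | 7.04 | 7.48 | 7.85 |

The increments $\lambda_{r+1}-\lambda_r=(\lambda_r+1)/(2r+1)$ decrease in $r$, and are below $0.13$ for $r\ge11$.

For $11\le r\le15$ we have $\beta<0.72$, so (14) follows from $5+3\lambda_{11}<10.93$. For $r\ge16$ and any $a$, it follows from $5+\frac{25}6\lambda_{16}<15.73$.

The left side of (15) is always less than $12$, and for $r=11$ it is less than $10.32$. ∎

## 5. Proof of Theorem 2

Normalise the total weight to $1$ and let $p\in\mathcal P$. Apply Proposition 3 along a sequence $a\to\infty$. Some pair $(A,w)$ occurs infinitely often.

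If $y_w(A)=0$, add $w$ to $A$. Otherwise $\Pi(y_w(A))\to1$, and we add $w$ to $A'$. In either case the two classes have weights at most $p^r$ and $q^r$.

Now take $p=\lfloor k/2\rfloor/k$. By induction on $k$, split the two classes into $\lfloor k/2\rfloor$ and $\lceil k/2\rceil$ parts respectively. Each part has weight at most $k^{-r}$. ∎

## 6. Proof of Theorem 1

For smaller $r$, we round the shared vertex by moving vertices of low degree.

**Lemma 5.** Let $r\ge4$. Let $P,Q$ be polynomials of degree at most $r$ with nonnegative coefficients and no constant term. Suppose $P(x)+zQ(x)\le\tau$, where $x\ge0$, $\tau>0$ and $0<z<1$. Define $\pi\in(0,1)$ by
$$\frac z{1-z}=a_r\frac\pi{1-\pi}.$$
Then there are $x_0,x_1\ge0$ with
$$P(x_0)\le\tau,\qquad (P+Q)(x_1)\le\tau,\qquad (1-\pi)x_0+\pi x_1\ge x .$$

*Proof.* The cases $x=0$, $P=0$ and $Q=0$ are immediate. Otherwise rescale so that $x=\tau=1$. Take $x_0=u$ and $x_1=s$, where $P(u)=1$ and $(P+Q)(s)=1$. Then $u>1$, and we may assume $s<1$.

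Since $Q(1)\ge Q(s)/s$, we have $z\le s(1-P(1))/(1-P(s))$. The polynomial $P(t)$ is a convex combination of the monomials $(t/u)^j$ with $1\le j\le r$.

The ratio $(1-u^{-j})/(1-(s/u)^j)$ increases in $j$. This follows by logarithmic differentiation, because $t/(e^t-1)$ decreases. Hence $z\le s(u^r-1)/(u^r-s^r)$, which rearranges to
$$\frac z{1-z}\le\frac{u-1}{1-s}\cdot\frac{\Sigma_1}{\Sigma_2},\qquad \Sigma_1=\sum_{j=0}^{r-1}u^j,\qquad \Sigma_2=\frac{u^r}s+\sum_{j=0}^{r-2}s^j .$$
It suffices to show $\Sigma_1\le a_r\Sigma_2$, since then $\pi(1-s)\le(1-\pi)(u-1)$, as required.

Put $\sigma=u^{r/2}-1$ and $\delta=(r-1)(r-2)/(6r)$. For $|\theta|\le1$ we have $\cosh(\theta t)-1\le\theta^2(\cosh t-1)$. This gives
$$u^j+u^{r-j}\le2(1+\sigma)+(1-2j/r)^2\sigma^2 .$$
Summing over $1\le j<r$, we obtain
$$\Sigma_1\le r+(r-1)\sigma+\delta\sigma^2 .$$

Next, $s^2\ge\frac43s-\frac49$, so the AM–GM inequality gives
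$$\Sigma_2\ge\frac{(1+\sigma)^2}s+\frac73s+\frac59\ge3.6+3.05\sigma .$$
Since $s<1$, the middle expression is also at least $3.6+2\sigma+\sigma^2$. Combining these two bounds with weights $a_r-\delta\ge0$ and $\delta$ gives
$$a_r\Sigma_2\ge3.6a_r+(3.05a_r-1.05\delta)\sigma+\delta\sigma^2 .$$

Finally, $3.6a_r\ge r$ and $3.05a_r-1.05\delta\ge r-1$. Both are checked directly for $r=4$. For $r\ge5$ they read $r\ge4.5$ and $0.045r\ge0.1525+0.35/r$. ∎

**Lemma 6.** Let $4\le r\le15$ and $p\in\mathcal P$. Let $L$ be a finite set whose subsets $g$ with $|g|<r$ have weights $\omega_g\ge0$ summing to $1$. Put $P_S(x)=\sum_{g\subseteq S}\omega_gx^{r-|g|}$. Then some $S\subseteq L$ and $x\in[0,1]$ satisfy
$$P_S(x)\le p^r,\qquad P_{L\setminus S}(1-x)\le q^r .$$

*Proof.* Add $n\ge r$ new vertices. Spread each weight $\omega_g$ uniformly over the $r$-sets formed by $g$ and $r-|g|$ new vertices. Apply Proposition 3 with $a=a_r$, and let $n\to\infty$.

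Along a subsequence, $S=A\cap L$ and $S'=A'\cap L$ are constant, $y$ converges, and the proportion of new vertices in $A$ tends to some $x$. If the shared vertex is new, then $S'=L\setminus S$ and we are done in the limit.

Otherwise the shared vertex is a fixed $w\in L$, and in the limit
$$P_S(x)+(1-y)(P_{S+w}-P_S)(x)\le p^r,$$
$$P_{S'}(1-x)+\Pi(y)(P_{S'+w}-P_{S'})(1-x)\le q^r .$$
If $y\in\{0,1\}$, we are done. Otherwise apply Lemma 5 to each inequality, obtaining $\pi,x_0,x_1$ and $\pi',x_0',x_1'$. By the definition of $\Pi$,
$$\frac\pi{1-\pi}=\frac{1-y}{a_ry},\qquad \frac{\pi'}{1-\pi'}=\frac{a_ry}{1-y}.$$
Hence $\pi'=1-\pi$, and adding the two conclusions gives
$$(1-\pi)(x_0+x_1')+\pi(x_1+x_0')\ge1 .$$
If $x_0+x_1'\ge1$, use the set $S$ and the number $\min(x_0,1)$. Otherwise $x_1+x_0'\ge1$, and we use $S+w$ and $\min(x_1,1)$. ∎

*Proof of Theorem 1.* By Theorem 2 we may assume $r\le15$. Let $p=\lfloor k/2\rfloor/k$ and $\Delta=m^{2r/(2r+1)}$. Let $L$ be the set of vertices of degree greater than $m^{(2r-1)/(2r+1)}$. Then $|L|\le rm^{2/(2r+1)}$, so only $O(\Delta)$ edges lie inside $L$.

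Set these edges aside. If none remain, any partition works. Otherwise apply Lemma 6, taking $\omega_g$ to be the proportion of remaining edges $e$ with $e\cap L=g$.

Put $S$ in the first class and $L\setminus S$ in the second. Put each other vertex in the first class independently with probability $x$, and otherwise in the second. The expected numbers of remaining edges in the two classes are at most $p^rm$ and $q^rm$.

By the Efron–Stein inequality, each count has variance at most $\sum_{v\notin L}\deg(v)^2\le r\Delta^2$. By Chebyshev's inequality, some outcome has at most $p^rm+O(\Delta)$ and $q^rm+O(\Delta)$ edges in the two classes, including the edges set aside.

By induction on $k$, split these classes into $\lfloor k/2\rfloor$ and $\lceil k/2\rceil$ parts. Each part contains at most $m/k^r+O_{r,k}(\Delta)$ edges. ∎

## 7. Uniformity is necessary

Bollobás and Scott also conjectured a version for hypergraphs with $m_j$ edges of size $j$, for $j\le r$ (see [8, Conjecture 1.4]). It is equivalent to the existence of a bipartition in which each class contains at most $\sum_j2^{-j}m_j+o(m)$ edges. Lin and Zeng [8] proved it for $r=3$.

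**Proposition 7.** This conjecture is false for $r\ge6$.

*Proof.* On $n$ vertices, choose 6-edges independently so that their expected number is $64\binom n2$. Add a vertex $v$ and all $m_3=\binom n2$ triples containing $v$.

By Chernoff's inequality and a union bound, we may assume that every set of $xn/2$ original vertices, for $0\le x\le2$, contains $(x^6+o(1))m_3$ of the 6-edges. The conjectured bound is then $(1.125+o(1))m_3$.

Suppose the class of $v$ has $xn/2$ original vertices. Up to $o(m_3)$, the two classes contain $(x^6+x^2/4)m_3$ and $(2-x)^6m_3$ edges. The first coefficient exceeds $1.1259$ if $x\ge0.98$, and the second exceeds $1.126$ if $x\le0.98$. ∎
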